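\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ol}{\overline}
\newcommand{\IY}{\bar{I}Y}
\newcommand{\Xss}{X^{\mathrm{ss}}}
\newcommand{\vir}{\mathrm{vir}}
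\newcommand{\tw}{\mathrm{tw}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ft}{\operatorname{ft}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[Quasimaps with sphere bubbles]{Quasimaps with sphere bubbles and Gromov--Witten theory of quotients in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend stable quasimaps from quotients of affine varieties to quotients of smooth projective varieties, and of varieties projective over an affine base, by allowing sphere bubbles in the fibers. We prove that the moduli spaces are proper Deligne--Mumford stacks with virtual classes. In every genus, the classes they define on the moduli space of stable curves equal the Gromov--Witten classes of the quotient, after a change of variables that is determined in genus zero. No positivity is assumed, and the quotient may be an orbifold. The proof is by a degeneration of the moduli space. For affine targets it gives a short new proof of Zhou's wall-crossing formula.
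\end{abstract}

\maketitle
\tableofcontents

Suppose a complex reductive group $G$ acts on a smooth polarized variety $(X,L)$, and the GIT quotient $Y=[\Xss/G]$ is a compact orbifold. Curves in $Y$ can be counted in two ways. Gromov--Witten theory counts maps to $Y$. Gauge theory counts principal $G$-bundles $P$ on a curve together with a section of $P(X)=P\times_GX$; in symplectic terms, it counts vortices. The basic problem of gauged Gromov--Witten theory is to relate the two counts. It was solved by Woodward \cite{W} when the curve is smooth and fixed, and by Zhou \cite{Zhou} when $X$ is affine. This paper solves it when the curve varies over $\ol M_{g,n}$ and $X$ is projective, or more generally projective over an affine variety.

The first difficulty is to find the moduli space. A quasimap, in the sense of Ciocan-Fontanine, Kim and Maulik \cite{CKM}, is a nodal curve with a bundle $P$ and a section of $P(X)$ that is semistable outside finitely many smooth unmarked points. For affine $X$, stable quasimaps form a proper stack. When the action on $\Xss$ is free, Venugopalan \cite{Ven} identified this space with a space of stable vortices on surfaces with cylindrical ends. Stable vortices also make sense for other targets, where holomorphic spheres bubble off in the fibers of $P(X)$. It is predicted in \cite{Ven} that the quasimap space remains compact for more general targets without spheres, and it is noted there that in the presence of spheres quasimaps would have to carry bubbles.

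A \emph{bubbled quasimap} is a quasimap with trees of rational curves in the fibers of $P(X)$, attached at smooth unmarked points. In addition to the usual $n$ markings, which map to $Y$, we allow $m$ \emph{light markings}, which map to the stack $[X/G]$. Bubbles and light markings count as base points. For each $k\in\{0,1,\dots,\infty\}$ there is a stability condition that allows base points of length at most $k$ and rational tails of weight greater than $k$. We write $Q^k_{g,n|m}(X,\beta)$ for the stack of $k$-stable objects of class $\beta\in H_2^G(X,\Q)$. The definitions are in Section \ref{sec:def}. For $k=\infty$ and $m=0$ the objects have the shape of stable vortices: a stable curve, chains of cylinders at its nodes and markings, and spheres in the fibers. The first result is the following.

\begin{theorem}\label{thm:cpt}
Let $X$ be a smooth polarized $G$-variety that is projective over an affine variety, with $\Xss=X^{\mathrm s}\neq\emptyset$ and proper quotient $Y$ (Assumption \ref{ass}). Let $2g-2+n>0$. For all $k$, $m$ and $\beta$, the stack $Q^k_{g,n|m}(X,\beta)$ is a proper Deligne--Mumford stack with a perfect obstruction theory. For $k=m=0$ it is the stack of twisted stable maps to $Y$. If every morphism $\P^1\to X$ is constant, then for $k=\infty$ and $m=0$ it is the stack of stable quasimaps without bubbles.
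\end{theorem}

Bubbles in the fibers are familiar when the curve is fixed. They appear in Ott's compactness theorem for vortices \cite{Ott} and in the stable gauged maps of Gonz\'alez, Solis and Woodward \cite{GSW}. For varying curves, Oh \cite{Oh} constructed quasimaps to fiber bundles whose fibers are quotients of affine varieties. Tian and Xu \cite{TX} use analysis on surfaces with cylindrical ends to construct virtual cycles for the gauged linear sigma model.

Let $\IY$ be the rigidified inertia stack of $Y$; it is $Y$ itself if the action on $\Xss$ is free. Let $\gamma_1,\dots,\gamma_n\in H^*(\IY)[\psi]$ and $t\in H^*_G(X)[\psi]$. We write $\gamma_i(x_i)$ for the class obtained by evaluating at the marking $x_i$ and replacing $\psi$ by the cotangent class of the coarse curve at $x_i$. The class $t(y_j)$ at a light marking $y_j$ is defined in the same way. Let $\ft$ be the forgetful map to $\ol M_{g,n}$, and set
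\begin{equation}\label{eq:omega}
\Omega^k_{g,n}(\gamma_1,\dots,\gamma_n;t)=\sum_{\beta,m}\frac{q^\beta}{m!}\,
\ft_*\Big(\prod_{i=1}^n\gamma_i(x_i)\prod_{j=1}^mt(y_j)\cap[Q^k_{g,n|m}(X,\beta)]^\vir\Big).
\end{equation}
For $k=0$ there are no light markings, and \eqref{eq:omega} is the descendant Gromov--Witten class $\Omega^Y_{g,n}(\gamma_1,\dots,\gamma_n)$ of the quotient.

Bubbled quasimaps on a parametrized $\P^1$ define a series $I(t,z)$ with coefficients in $H^*(\IY)[z,z^{-1}]$, see \eqref{eq:I}. Let
\[
\mu(t,z)=[zI(t,z)-z]_+,
\]
where $[\,\cdot\,]_+$ keeps the non-negative powers of $z$. Let $p_r:\ol M_{g,n+r}\to\ol M_{g,n}$ forget the last $r$ markings. The next theorem is the main result.

\begin{theorem}\label{thm:main}
Let $X$, $G$, $g$, $n$ be as in Theorem \ref{thm:cpt}. Then, as series with coefficients in $H_*(\ol M_{g,n},\Q)$,
\[
\Omega^\infty_{g,n}(\gamma_1,\dots,\gamma_n;t)=\sum_{r\ge0}\frac1{r!}\,p_{r*}\,
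\Omega^Y_{g,n+r}\big(\gamma_1,\dots,\gamma_n,\mu(t,-\psi),\dots,\mu(t,-\psi)\big).
\]
The same formula holds for $\Omega^k_{g,n}$ if $\mu$ is replaced by its terms of degree at most $k$.
\end{theorem}

Thus one series, a form of the quantum Kirwan map, relates the two theories in all genera. For a fixed curve, a relation of this kind was first proved by Gaio and Salamon \cite{GS} under monotonicity and asphericity hypotheses, and then by Woodward \cite{W} for projective targets. For affine $X$ and $t=0$, the formula was conjectured by Ciocan-Fontanine and Kim. It was proved for special targets in \cite{CK1,CK2,CJR} and for all affine targets by Zhou \cite{Zhou}; see \cite{GZZ} for affine targets with light markings. Theorem \ref{thm:main} also applies to the quotient of a singular projective variety whose semistable locus is smooth and stable. Indeed, an equivariant resolution with a suitable polarization has the same quotient \cite{Rei}. Consequences of the theorem are given in Section \ref{sec:cor}, and non-compact quotients are treated in Section \ref{sec:noncpt}.

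The proof changes $k$ by one at a time, as in \cite{Zhou}. The difficulty is that a curve may have several rational tails of weight $k$, each with its own scaling automorphism. Zhou handles this by a sequence of blow-ups of the stack of curves, followed by localization on a master space. We use a degeneration instead. If the nodes of these tails have smoothing parameters $\tau_1,\dots,\tau_l$, we introduce scales $s_1,\dots,s_l$ subject to
\[
\tau_1s_1=\dots=\tau_ls_l=\lambda .
\]
This produces a proper family over the $\lambda$-line with general fiber $Q^k$. Its special fiber has one piece for each number of tails that split off, and these pieces are the terms of the formula. The use of scales, and of a linear equivalence between two fibers, is modeled on Woodward's scaled gauged maps \cite{W}. There the scale is measured against a fixed curve. Here it is measured against the component to which the tail is attached, which allows the curve to vary and degenerate.

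The paper is algebraic throughout. We do not extend the homeomorphism of \cite{Ven} to non-affine targets, and we do not treat non-algebraic symplectic manifolds.

Section \ref{sec:def} defines the moduli spaces, and Section \ref{sec:cpt} proves Theorem \ref{thm:cpt}. Section \ref{sec:tails} studies scaled tails and the series $\mu$. Section \ref{sec:deg} constructs the degeneration. The proof of Theorem \ref{thm:main} is in Section \ref{sec:wall}. The results that we quote are stated in the appendix.

\section{Description of quasimaps with bubbles}\label{sec:def}

\subsection{Targets and curves}
We work over $\C$. Chow groups and (co)homology have rational coefficients.

\begin{assumption}\label{ass}
$G$ is a reductive group, $X$ is a smooth irreducible $G$-variety that is projective over an affine variety, and $L$ is an ample $G$-line bundle. Write $R=\bigoplus_{j\geq0}R_j$, where $R_j=H^0(X,L^j)$. We assume
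\begin{enumerate}
\item $\Xss=X^{\mathrm s}\neq\emptyset$;
\item $R_0^G=\C$.
\end{enumerate}
\end{assumption}

Then $Y=[\Xss/G]$ is a smooth proper Deligne--Mumford stack. We replace $L$ by a power, so that $R$ is generated by $R_0$ and $R_1$, and $R^G$ is generated by a basis $f_0,\dots,f_N$ of $R_1^G$. The unstable locus is the common zero set of the $f_j$.

Twisted curves are balanced, and their markings are gerbes without chosen sections, as in \cite{AGV}. They form a smooth stack $\fM^\tw_{g,n}$. A twisted curve is denoted by $\cC$ and its coarse curve by $C$. A \emph{special point} of a component is a point of its normalization lying over a node or a marking. A \emph{tail} is a rational component with one special point, and a \emph{bridge} is a rational component with two. On $\IY$, let $\iota$ be the involution that inverts the band, and let $\mathbf a$ be the locally constant function given by the order of the band. If $G$ acts freely on $\Xss$, all curves below are ordinary nodal curves and $\mathbf a=1$.

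\subsection{Definitions}

\begin{definition}[Bubbled quasimap]\label{def:bq}
A \emph{bubbled quasimap} of type $(g,n|m)$ consists of the following data.
\begin{enumerate}
\item A connected twisted curve $(\cC,x_1,\dots,x_n)$ of genus $g$, and a principal $G$-bundle $P$ on it such that $\cC\to BG$ is representable.
\item A nodal curve $\hat C$, obtained by attaching trees of projective lines to $C$ at distinct smooth unmarked points, with the map $\rho:\hat C\to C$ that collapses the trees. We put $\hat\cC=\hat C\times_C\cC$.
\item Distinct smooth points $y_1,\dots,y_m$ of $\hat C$, different from the $x_i$.
\item A section $u$ of the pullback of $P(X)$ to $\hat\cC$.
\end{enumerate}
They are subject to two conditions.
\begin{enumerate}
\item[(a)] The section $u$ takes the nodes and markings of $\cC$, and the generic point of each component of $\cC$, to $P(\Xss)$.
\item[(b)] A collapsed line on which $u$ is constant contains at least three points that are nodes or light markings $y_j$.
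\end{enumerate}
Families are defined by the same data on flat families of curves, with the conditions imposed on geometric fibers. They form a stack $\fG_{g,n|m}$. The \emph{class} $\beta\in H_2^G(X,\Q)$ is that of the map $\hat\cC\to[X/G]$.
\end{definition}

Near a stacky point, $u^*L$ is trivialized by one of the $f_j$. So $u^*L$ is pulled back from a line bundle on $\hat C$, for which we use the same notation. Set
\[
\hat M=u^*L\otimes\cO(y_1+\dots+y_m).
\]
The \emph{degree} of the bubbled quasimap is $d=\deg\hat M=\beta(L)+m$. The \emph{weight} of a component of $C$ is the degree of $\hat M$ on that component together with the trees attached to it. The \emph{length} of a point $p\in C$ is
\begin{equation}\label{eq:length}
\ell(p)=\min_j\operatorname{ord}_p\big(f_j(u)|_C\big)+\deg\big(u^*L|_{\rho^{-1}(p)}\big)+\#\{j:\rho(y_j)=p\}.
\end{equation}
Points of positive length are \emph{base points}. A point that carries a tree is a base point: by (b), a leaf of the tree is non-constant or contains light markings.

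\begin{definition}[Stability]\label{def:stab}
Let $2g-2+n>0$ and $k\geq0$. A bubbled quasimap is \emph{$k$-stable} if all lengths are at most $k$, all tails of $C$ have weight greater than $k$, and all bridges of $C$ have positive weight.
\end{definition}

Tails and bridges refer to $(C,x_1,\dots,x_n)$; bubbles and light markings do not create special points on it. In degree $d$, all $k\geq d$ give the same condition, which we denote by $k=\infty$.

For $X=\C^{N+1}$, $G=\C^*$ and $m=0$ we obtain quasimaps to $\P^N$. Such a quasimap is a nodal marked curve with a line bundle $M$ and sections $\sigma_0,\dots,\sigma_N$, whose common zeros are finitely many smooth unmarked points. We write $\fQ_{g,n}(d)$ for the stack of those of degree $d$. On it, $k$-stability is the $\epsilon$-stability of \cite{Toda,CKM} for $k\le1/\epsilon<k+1$.

\subsection{Virtual classes}
We use derived stacks to keep track of obstruction theories. The facts that we need are in Theorem \ref{thm:vir}. Fiber products of moduli stacks carry the derived fiber product structure.

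\begin{lemma}[Obstruction theory]\label{lem:qs}
The stack $\fG_{g,n|m}$ is algebraic and locally of finite type. It has a natural derived structure that is quasi-smooth over $\fM^\tw_{g,n}$.
\end{lemma}

\begin{proof}
Let $\mathfrak B$ be the stack of the data (1)--(3). The stack of $G$-bundles is algebraic and smooth over $\fM^\tw_{g,n}$ \cite[\S2.4]{CCK}. The same holds for the stack of $(\rho,y_1,\dots,y_m)$. Indeed, adding markings to the trees gives a smooth cover of it by relative Fulton--MacPherson spaces of the smooth unmarked locus of $C$, and these are smooth over the base \cite{FM}. So $\mathfrak B$ is smooth over $\fM^\tw_{g,n}$.

Conditions (a) and (b) are open. Hence $\fG_{g,n|m}$ is open in the stack of sections $u$ over $\mathfrak B$, which is algebraic and locally of finite type \cite{Ols1}. We give it the structure of the derived stack of sections. Its tangent complex relative to $\mathfrak B$ is $R\Gamma(\hat\cC,u^*T^{\mathrm{vert}}P(X))$, which lies in degrees $0$ and $1$.
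\end{proof}

There are evaluation maps $\ev_i$ to $\IY$ at the markings $x_i$, and evaluation maps to $[X/G]$ at the light markings. The class $\psi$ at $y_j$ is that of the cotangent line of $\hat C$.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\mathfrak D$ be the smooth stack of twisted curves with a chosen node that separates them into pieces of types $(g',n'+1)$ and $(g'',n''+1)$, with a given distribution of the markings. Then, as derived stacks,
\[
\fG_{g,n|m}\times_{\fM^\tw_{g,n}}\mathfrak D=\bigsqcup\ \fG_{g',n'+1|m'}\times_{\IY}\fG_{g'',n''+1|m''}.
\]
The union is over the distributions of the light markings. The maps to $\IY$ are $\ev$ and $\iota\circ\ev$ at the two new markings.
\end{lemma}

\begin{proof}
The trees and the light markings avoid the node, so each belongs to one of the pieces. Near the node, $(P,u)$ is a map to $Y$. The rest is as for twisted stable maps \cite[\S5]{AGV}. The curve is the pushout of its two pieces along the nodal gerbe. So, over any derived base, $(P,u)$ amounts to its restrictions to the pieces and an isomorphism of the two induced maps from the gerbe to $Y$. Representable maps from cyclic gerbes to $Y$ are parametrized by $\IY$. This stack acquires no derived structure, because $Y$ is smooth and the gerbes have no higher coherent cohomology. The balancing condition accounts for $\iota$.
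\end{proof}

Generating series have coefficients in the Novikov ring $\Lambda$. It consists of the sums $\sum a_\beta q^\beta$ that have, for each $d$, finitely many terms with $\beta(L)\le d$. They are formal power series in $t$. We take $t$ to be even; odd classes are included by giving them anticommuting coefficients.

\section{Proof of compactness}\label{sec:cpt}

\subsection{From bubbles to base points}
The following construction is the usual contraction of stable maps to quasimaps. Compare Popa and Roth \cite{PR}, and \cite{GSW} for gauged maps.

\begin{lemma}[Collapsing the trees]\label{lem:collapse}
Let $\rho:\hat C\to C$ be a family over a scheme $S$ as in Definition \ref{def:bq}, and let $\hat M$ be a line bundle of non-negative degree on each collapsed line. There are a line bundle $M$ on $C$ and a map $\delta:\rho_*\hat M\to M$, compatible with base change, such that $\delta$ is an isomorphism wherever $\rho$ is. On a geometric fiber,
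\[
M=\hat M|_C\Big(\sum_pe_p\,p\Big),\qquad e_p=\deg\hat M|_{\rho^{-1}(p)},
\]
and $\delta$ is restriction to $C$ followed by the natural inclusion.
\end{lemma}

\begin{proof}
Let $F=\rho_*\hat M$. If $T$ is the tree over $p$ in a geometric fiber, then $H^1(T,\hat M(-p))=0$ and $h^0(T,\hat M(-p))=e_p$. So on that fiber $R^1\rho_*\hat M=0$, and $F$ is an extension of $\hat M|_C$ by a torsion sheaf of length $e_p$ at each $p$. By the vanishing, $F$ is flat over $S$ and commutes with base change.

The sheaf $F$ is invertible away from the trees. Near the trees, $C$ is a smooth curve over $S$. So $F$ locally has a resolution $0\to F_1\to F_0\to F\to0$ by vector bundles with $\operatorname{rk}F_0=\operatorname{rk}F_1+1$. Put
\[
M=\det F=\mathcal{H}om(\det F_1,\det F_0),\qquad \delta(e)=e\wedge(\,\cdot\,).
\]
These do not depend on the resolution. On a fiber, near $p$, write $F$ as the sum of a line bundle and a torsion sheaf. Then $\delta$ is zero on the torsion sheaf and vanishes to order $e_p$ on the line bundle.
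\end{proof}

Let $W=\Spec R$ be the affine cone over $X$. The group $G'=G\times\C^*$ acts on it, and we linearize by the character of the second factor. Then $W^{\mathrm{ss}}$ is the set where some $f_j\neq0$. It is a $\C^*$-bundle over $\Xss$, so $W^{\mathrm{ss}}=W^{\mathrm s}$ and $[W^{\mathrm{ss}}/G']=Y$. Let $\fQ^W_{g,n}(d)$ be the stack of prestable quasimaps of degree $d$ to $[W/G']$. In general $W$ is too singular for the usual obstruction theory on this stack to be perfect. We use it only to prove properness.

For a family of bubbled quasimaps, $u$ and Lemma \ref{lem:collapse} give maps
\[
P(R_0)\to\rho_*\cO=\cO,\qquad P(R_1)\to\rho_*u^*L\to\rho_*\hat M\to M .
\]
They extend to a map of algebras $P(R)\to\bigoplus_jM^j$, because the relations hold on the schematically dense open set where $\rho$ is an isomorphism. This is a quasimap to $[W/G']$. The images $\sigma_j$ of the $f_j$ define a quasimap $(C,M,\sigma)$ to $\P^N$. Writing $\fG_{g,n|m}(d)$ for the part of degree $d$, we obtain morphisms
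\[
c:\fG_{g,n|m}(d)\longrightarrow\fQ^W_{g,n}(d)\longrightarrow\fQ_{g,n}(d).
\]
By Lemma \ref{lem:collapse} and \eqref{eq:length}, the morphism $c$ preserves weights and lengths.

\subsection{Properness}

\begin{proposition}[Properness of the collapsing map]\label{prop:c}
For all $g,n,m,d\geq0$, the morphism $c$ is proper and of Deligne--Mumford type.
\end{proposition}

\begin{proof}
{\sc Step 1}: \emph{The morphism $\fQ^W_{g,n}(d)\to\fQ_{g,n}(d)$ is proper and of Deligne--Mumford type.}

For $l$ with $2g-2+n+l>0$, let $U_l$ be the stack of $(0+)$-stable quasimaps to $\P^N$ of genus $g$ and degree $d$ with $n+l$ markings. Forgetting the last $l$ markings, without changing the curve, is a smooth map $U_l\to\fQ_{g,n}(d)$. As $l$ varies, these maps cover $\fQ_{g,n}(d)$.

The pullback of $\fQ^W_{g,n}(d)$ to $U_l$ is the stack of $(0+)$-stable quasimaps to $[W/G']$ whose last $l$ markings are untwisted. The last condition is open and closed. By Theorem \ref{thm:cck}, both this stack and $U_l$ are proper Deligne--Mumford stacks. So the map between them is proper, and Step 1 follows by descent.

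\smallskip
For the remaining steps, fix a scheme $S$ of finite type and a family in $\fQ^W_{g,n}(d)$ over $S$, with curve $\cC$, bundles $P$ and $M$, and base locus $B\subset C$. Let $\fG_S$ be the pullback of $\fG_{g,n|m}(d)$ to $S$. The family gives a section of $P(\Spec R_0)$. Let $\mathcal Z\subset P(X)$ be the preimage of this section and let $Z$ be its coarse space. Locally on $S$, the space $Z$ is projective over $S$. It agrees with $\mathcal Z$ over a neighborhood of $B$. The family also gives a section $u_0$ of $\mathcal Z$ over $\cC\setminus B$, and an isomorphism $M\cong u_0^*L$ there.

\smallskip
{\sc Step 2}: \emph{$\fG_S$ is a Deligne--Mumford stack, separated and of finite type over $S$.}

Let $\mathcal K$ be the stack of the data $(\rho,y,u)$ of degree $d$ on the given $(\cC,P)$, with $u$ taking values in $\mathcal Z$. By (b), these are twisted stable maps of bounded degree to the fibers of $\mathcal Z\to S$. They are singled out by the closed condition that the first $n$ markings lie over $x_1,\dots,x_n$, and by open conditions. By Theorem \ref{thm:av}, $\mathcal K$ is Deligne--Mumford, separated and of finite type over $S$. Over $\mathcal K$, the stack $\fG_S$ parametrizes isomorphisms $\det\rho_*\hat M\cong M$ that respect the maps from $P(R_1)$. So $\fG_S\to\mathcal K$ is representable, separated and of finite type.

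\smallskip
{\sc Step 3}: \emph{Limits exist.}

Let $S$ be the spectrum of a discrete valuation ring, and let a point of $\fG_S$ over the generic point be given. After a finite base change, the stable map $(\hat C,y)\to Z$ on the generic fiber extends over $S$. Let $\rho:\hat C\to C$ be its composition with the projection.

Stabilize $\rho$ as an unmarked map to $C$. On the generic fiber the result is the identity of $C$. By separatedness of the space of stable maps, the result is the identity over all of $S$. Hence each fiber of $\rho$ is a point, or a tree of rational curves that meets the rest of the curve in at most two points.

On $\rho^{-1}(C\setminus B)$ the stable map agrees with $u_0\circ\rho$, since this holds on the generic fiber. The light markings lie over $B$, since $B$ is closed. So a tree over a point of $C\setminus B$ would be constant and unmarked. Such a tree has a component with at most two special points, which contradicts stability. Therefore $\rho$ is an isomorphism over $C\setminus B$.

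Now glue the stable map near $B$ to the section $u_0$ on $\cC\setminus B$. The result is a family of bubbled quasimaps. The associated quasimap to $[W/G']$ is identified with the given one on the generic fiber and on $\cC\setminus B$, and the two identifications agree on the overlap. The complement consists of finitely many closed points at which $C$ is a regular surface. So the identification extends over them. This verifies the valuative criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cpt}]
The $k$-stable locus in $\fG_{g,n|m}(d)$ is the preimage under $c$ of the $k$-stable locus in $\fQ_{g,n}(d)$. The latter is open, and is a proper Deligne--Mumford stack by Theorem \ref{thm:cck}. By Proposition \ref{prop:c} the same holds for the former. The class $\beta$ is locally constant. So each $Q^k_{g,n|m}(X,\beta)$ is proper, and only finitely many classes occur in each degree. Lemma \ref{lem:qs} gives the perfect obstruction theory.

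If $k=0$, there are no base points, and hence no trees or light markings. Then $(P,u)$ is a twisted stable map to $Y$, with the usual derived structure. If $m=0$ and every morphism $\P^1\to X$ is constant, condition (b) excludes all trees.
\end{proof}

\section{Scaled tails}\label{sec:tails}

\subsection{The moduli space}
Let $k=\beta(L)+m\geq1$. Let $\fT_{\beta,m}\subset\fG_{0,1|m}$ be the open substack of objects of class $\beta$ for which $C$ is irreducible. We denote the marking by $\infty$.

\begin{definition}[Scaled tail]
A \emph{scaled tail} is an object of $\fT_{\beta,m}$ together with a cotangent vector $s\in T^\vee_\infty C$. It is \emph{stable} if $s\neq0$ or if no point has length $k$. Stable scaled tails form a stack $A_{\beta,m}$.
\end{definition}

The locus $s\ne0$ consists of bubbled quasimaps on the affine line modulo translation. It is an algebraic counterpart of a space of vortices on the plane \cite{Zil,W}. A single tail with a scale also underlies Zhou's master space \cite{Zhou}.

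\begin{proposition}[Compactness for scaled tails]\label{prop:A}
The stack $A_{\beta,m}$ is a proper quasi-smooth Deligne--Mumford stack. For each $k$, it is non-empty for only finitely many $(\beta,m)$.
\end{proposition}

\begin{proof}
It is open in a line bundle over $\fT_{\beta,m}$, so it is quasi-smooth. By Proposition \ref{prop:c}, it is enough to prove the other statements for quasimaps of degree $k$ to $\P^N$.

Consider the chart $\sigma_0(\infty)\neq0$. Choose an affine coordinate $w$ on $C\setminus\infty$ and write the $\sigma_j$ as polynomials in $w$. We may assume that $\sigma_0$ is monic of degree $k$ and has no $w^{k-1}$ term. This fixes $w$ up to scaling. For $j\geq1$ write $\sigma_j=b_j\sigma_0+h_j$ with $\deg h_j<k$, and write $s=s_0\,d(1/w)$. The numbers $b_j$ are the coordinates of the image of $\infty$ in $\P^N$.

The other parameters are $s_0$ and the coefficients of $\sigma_0-w^k$ and of the $h_j$. Under scaling of $w$, the number $s_0$ has weight $1$, and a coefficient of $w^{k-i}$ has weight $i$. The scaled tail is unstable exactly when all these parameters vanish. So the stack is a bundle of weighted projective stacks over $\P^N$.
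\end{proof}

\subsection{The change of variables}
Let $\zeta\in\C^*$ act on $A_{\beta,m}$ by $s\mapsto\zeta^{-1}s$. Let $z$ be the first Chern class of the standard representation of $\C^*$. The map $\check\ev=\iota\circ\ev_\infty$ and the classes $t(y_j)$ come from $\fT_{\beta,m}$, on which $\C^*$ acts trivially. By equivariant push-forward we define
\begin{equation}\label{eq:mu}
\mu_k(t,z)=\sum_{\beta(L)+m=k}\frac{q^\beta}{m!}\,\mathbf a\,\check\ev_*\Big(\prod_{j=1}^mt(y_j)\cap[A_{\beta,m}]^\vir\Big).
\end{equation}
Since $A_{\beta,m}$ is proper, this is a polynomial in $z$.

Let $\cP_{\beta,m}$ be the stack of objects of $\fT_{\beta,m}$ together with an isomorphism $w:(C,\infty)\to(\P^1,\infty)$. Let $\zeta\in\C^*$ act by $w\mapsto\zeta w$. Let $F_{\beta,m}$ be the fixed locus, with virtual normal bundle $N^\vir$. The next proof shows that $F_{\beta,m}$ is proper. Define
\begin{equation}\label{eq:I}
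I(t,z)=1+\sum_{\beta(L)+m>0}\frac{q^\beta}{m!}\,\mathbf a\,\check\ev_*\left(\frac{\prod_{j=1}^mt(y_j)\cap[F_{\beta,m}]^\vir}{e(N^\vir)}\right).
\end{equation}
For affine $X$ and $t=0$, this is the $I$-function of \cite{CCK,Zhou}. For projective $X$, it is a form of the localized gauged potential of \cite{W}.

\begin{proposition}[Scaled tails and the $I$-function]\label{prop:mu}
We have
\[
\sum_{k\geq1}\mu_k(t,z)=[zI(t,z)-z]_+=\mu(t,z).
\]
\end{proposition}

\begin{proof}
We apply virtual localization (Theorem \ref{thm:loc}) to $A_{\beta,m}$. The divisor $\{s=0\}$ is fixed, and its normal bundle has Euler class $\psi_\infty-z$. The insertions do not involve $z$ there. So its contribution contains only negative powers of $z$.

The assignment $w\mapsto s=d(1/w)$ defines an equivariant map $\cP_{\beta,m}\to\{s\neq0\}$. It is a torsor under the group of translations of $w$, on which $\C^*$ acts with weight one. Over the fixed locus of the base, such a torsor has a unique fixed section. So $F_{\beta,m}$ is identified with the rest of the fixed locus of $A_{\beta,m}$, with the same virtual class. In particular it is proper. Its virtual normal bundle in $A_{\beta,m}$ has Euler class $e(N^\vir)/z$. Its contribution is therefore the $(\beta,m)$ term of $zI$.

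The sum of the two contributions is a polynomial in $z$, so it equals the polynomial part of the second one.
\end{proof}

\section{A degeneration of the moduli space}\label{sec:deg}

In this section we fix $k\geq1$, a type $(g,n|m)$ with $2g-2+n>0$, and a class $\beta$. Let $d=\beta(L)+m$.

\subsection{Scaled curves}
A \emph{weighted curve} is a nodal marked curve with a non-negative integer weight on each component. In families, weights add when nodes are smoothed. Weighted curves form a stack that is \'etale over the stack of nodal curves \cite{Cos}. Let $\fM$ be the open substack of curves of type $(g,n)$ and total weight $d$ on which every tail has weight at least $k$ and every bridge has positive weight. It is smooth. It is of finite type, since there are at most $d$ tails and bridges. A \emph{$k$-tail} is a tail of weight exactly $k$.

On a curve in $\fM$, consider an unmarked rational tree of total weight $k$ that is attached at one node. It is irreducible. Indeed, a leaf takes up the whole weight, so the tree is a chain, and any other component would be a bridge of weight zero. Hence a $k$-tail can only specialize to a $k$-tail.

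It follows that the curves with a $k$-tail form a normal crossing divisor in $\fM$. Near a curve with $k$-tails $E_1,\dots,E_l$, its branches are $\{\tau_i=0\}$, where $\tau_i$ is a smoothing parameter for the node of $E_i$. The conormal line of the $i$-th branch is the tensor product of the two cotangent lines at this node.

\begin{construction}[Scaled curves]
Define an affine morphism $\fS\to\fM\times\bA^1$ as follows. Let $\lambda$ be the coordinate on $\bA^1$. Over a smooth chart $U$ of $\fM$ with parameters $\tau_1,\dots,\tau_l$ as above, it is the spectrum of
\[
\cO_U[\lambda,\lambda/\tau_1,\dots,\lambda/\tau_l]=\cO_U[\lambda,s_1,\dots,s_l]/(\tau_1s_1-\lambda,\dots,\tau_ls_l-\lambda).
\]
The right side is flat over $\C[\lambda]$, because its spectrum is smooth over a fiber product of copies of the multiplication map $\bA^2\to\bA^1$. So $\lambda$ and the $\tau_i$ are not zero divisors, which proves the equality. The left side does not depend on the choice or the order of the $\tau_i$, and an invertible $\tau_i$ may be omitted. So these algebras glue.
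\end{construction}

The fiber of $\fS$ over $\lambda\neq0$ is the open substack of $\fM$ of curves without $k$-tails. A point over $\lambda=0$ is a curve in $\fM$ together with a \emph{scale} for each $k$-tail $E$. The scale is the conormal vector $s_i\,d\tau_i$, that is, an element
\[
s_E\in T_p^\vee E\otimes T_p^\vee C',
\]
where $p$ is the node of $E$ and $C'$ is the rest of the curve.

Let $\fM^\tw$ be the stack of twisted curves whose weighted coarse curve lies in $\fM$, and whose stabilizers have order at most the largest order of a stabilizer in $Y$. Put $\fS^\tw=\fS\times_\fM\fM^\tw$, and let $\fS^\tw_\lambda$ denote its fibers over $\bA^1$.

For $r\geq0$, let $\mathfrak N_r$ be the stack of curves in $\fM^\tw$ with an ordered choice of $r$ distinct $k$-tails and a scale for each of them. It is a vector bundle over the smooth stack of twisted curves with $r$ chosen $k$-tails. Giving all other $k$-tails the scale zero defines a finite representable map
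\[
\nu_r:\mathfrak N_r\to\fS^\tw_0 .
\]
Let $a_1,\dots,a_r$ be the orders of the nodes of the chosen tails. They are locally constant functions on $\mathfrak N_r$.

\begin{lemma}[The special fiber of scaled curves]\label{lem:cycle}
The stack $\fS^\tw$ is pure-dimensional and flat over $\bA^1$. As cycles,
\[
[\fS_0^\tw]=\sum_{r\geq0}\frac1{r!}\,\nu_{r*}\big(a_1\cdots a_r\,[\mathfrak N_r]\big).
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:tw}, $\fS^\tw$ is given in smooth charts by the equations
\[
\tilde\tau_i^{\,a_i}s_i=\lambda,\qquad i=1,\dots,l.
\]
Here $\tilde\tau_i$ is the smoothing parameter of the twisted node of $E_i$, and $a_i$ is its order. This gives flatness and pure dimension.

In the chart, the components of $\{\lambda=0\}$ are indexed by subsets $\Sigma\subset\{1,\dots,l\}$. The component of $\Sigma$ is given by $\tilde\tau_i=0$ for $i\in\Sigma$ and $s_i=0$ for $i\notin\Sigma$. At its generic point, the ideal of the fiber is generated by $\tilde\tau_i^{\,a_i}$ for $i\in\Sigma$ and $s_i$ for $i\notin\Sigma$. So its multiplicity is $\prod_{i\in\Sigma}a_i$. Over the chart, $\mathfrak N_r$ is the disjoint union of the components with $|\Sigma|=r$, each taken $r!$ times.
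\end{proof}

\subsection{The family and its fibers}

\begin{definition}[Scaled quasimap]\label{def:M}
A \emph{scaled quasimap} is a bubbled quasimap of type $(g,n|m)$ and class $\beta$ whose weighted curve lies in $\fM$, together with a lift of this curve to $\fS$. It is \emph{stable} if
\begin{enumerate}
\item all lengths are at most $k$, and
\item in case $\lambda=0$, every point of length $k$ lies on a $k$-tail with non-zero scale.
\end{enumerate}
Let $\cM$ be the stack of stable scaled quasimaps.
\end{definition}

Stability is an open condition. For (1), this is semicontinuity of length. For (2), we work over $\lambda=0$. There $s_i\neq0$ forces $\tau_i=0$ in a neighborhood. So the $k$-tails with non-zero scale, with their nodes removed, form an open subset of the universal curve. The points of length at least $k$ outside this subset form a closed set, and its image in the base is closed.

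Thus $\cM$ is open in a base change of $\fG_{g,n|m}$. By Lemma \ref{lem:qs}, the projection
\[
\phi:\cM\to\fS^\tw
\]
is quasi-smooth. By Definition \ref{def:stab}, the fiber $\cM_\lambda$ over $\lambda\neq0$ is $Q^k_{g,n|m}(X,\beta)$.

\begin{lemma}[The special fiber of $\cM$]\label{lem:special}
The derived stack $\mathcal N_r=\cM\times_{\fS^\tw}\mathfrak N_r$ is a disjoint union, indexed by the decompositions $\beta=\beta_0+\dots+\beta_r$ and the distributions of the light markings into sets of sizes $m_0,\dots,m_r$, with $\beta_i(L)+m_i=k$ for $i\geq1$. Each piece is obtained as follows. Put
\[
Q'=Q^{k-1}_{g,n+r|m_0}(X,\beta_0).
\]
Let $\mathcal A_i\to Q'$ be the bundle with fiber $A_{\beta_i,m_i}$ associated with the $\C^*$-bundle of non-zero tangent vectors to the coarse curve at $x_{n+i}$. The piece is the derived preimage of the diagonal under
\[
(\ev_{n+i},\check\ev)_{i=1}^r:\ \mathcal A_1\times_{Q'}\dots\times_{Q'}\mathcal A_r\longrightarrow(\IY\times\IY)^r .
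\]
\end{lemma}

\begin{proof}
Cut the curve at the nodes of the $r$ chosen tails, and apply Lemma \ref{lem:glue} at each of them. We obtain objects of $\fT_{\beta_i,m_i}$, and a bubbled quasimap on a curve $C'$ with $n+r$ markings. Cutting does not change the number of special points of any component. So the original curve lies in $\fM$ exactly when the tails of $C'$ have weight at least $k$ and its bridges have positive weight.

The $k$-tails of $C'$ have scale zero. So on $C'$, Definition \ref{def:M} says that all lengths are at most $k-1$. Together, these conditions are $(k-1)$-stability.

On the $i$-th chosen tail $E_i$, the scale lies in $T_\infty^\vee E_i\otimes T^\vee_{x_{n+i}}C'$. It must be non-zero if $E_i$ has a point of length $k$. As $\C^*$ acts on $s$ with weight $-1$, this describes the fiber of $\mathcal A_i$.
\end{proof}

\subsection{Properness of the family}

\begin{proposition}\label{prop:M}
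The stack $\cM$ is Deligne--Mumford and proper over $\bA^1$.
\end{proposition}

\begin{proof}
The conditions in Definition \ref{def:M} depend only on the scaled curve and on the image under $c$. By Proposition \ref{prop:c}, we may assume that $\cM$ parametrizes scaled quasimaps to $\P^N$ with $m=0$. It is of finite type, because $\fM$ is.

\smallskip
{\sc Step 1}: \emph{The fiber $\cM_0$ is a proper Deligne--Mumford stack.}

Each $\mathcal N_r$ is a proper Deligne--Mumford stack, by Lemma \ref{lem:special}, Theorem \ref{thm:cpt} and Proposition \ref{prop:A}. The map $\bigsqcup_{r\le d/k}\mathcal N_r\to\cM_0$ is finite, representable and surjective. So $\cM_0$ has finite stabilizers, and it is separated and universally closed.

\smallskip
The other fibers are Deligne--Mumford by Theorem \ref{thm:cpt}. So all stabilizers of $\cM$ are finite, and $\cM$ is Deligne--Mumford. It remains to check the valuative criterion. Let $D$ be a complete discrete valuation ring with algebraically closed residue field, uniformizer $\pi$, valuation $v$ and fraction field $K$. Let a $K$-point of $\cM$ with $\lambda\in D$ be given. By Step 1 and Theorem \ref{thm:cpt}, we may assume that $e=v(\lambda)$ satisfies $0<e<\infty$.

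The $K$-point is then a $k$-stable quasimap. In any extension, the scale of a $k$-tail $E$ is forced to be $\lambda/\tau_E$. So an extension in $\cM$ is a family of quasimaps over $D$ whose special fiber has its weighted curve in $\fM$, has all lengths at most $k$, and satisfies
\begin{enumerate}
\item[($*$)] every $k$-tail $E$ has $v(\tau_E)\le e$, and every point of length $k$ lies on a $k$-tail with $v(\tau_E)=e$.
\end{enumerate}
After a finite base change, the $K$-point has a unique $k$-stable extension $(C,M,\sigma)$ over $D$. We show that the extension in $\cM$ is a uniquely determined blow-up of it.

\smallskip
{\sc Step 2}: \emph{Blowing up a point of length $k$.}

Let $p$ be a point of length $k$ in the special fiber of $C$. Write $\hat\cO_{C,p}=D[[w]]$, and let $J$ be the ideal generated by the $\sigma_j$. It reduces to $(w^k)$ modulo $\pi$. By Weierstrass preparation and division, $J=(h_0,\dots,h_N)$, where $h_0$ is a monic polynomial of degree $k$ and the other $h_j$ are polynomials of degree less than $k$. All coefficients other than the leading one of $h_0$ are divisible by $\pi$. After translating $w$, we may assume that $h_0$ has no $w^{k-1}$ term. Define
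\[
\alpha=\min\{v(c')/i:\ i\geq1,\ c'\text{ is the coefficient of $w^{k-i}$ in some }h_j\}\in\Q_{>0}\cup\{\infty\}.
\]

Let $\fb=(w-w_0,\pi^b)$, where $w_0\in\pi D$ and $b\geq1$. We claim that
\begin{equation}\label{eq:ideal}
J\subset\fb^k\quad\Longleftrightarrow\quad b\le\alpha\ \text{ and }\ \fb=(w,\pi^b).
\end{equation}
A series lies in $\fb^k$ exactly when its coefficient of $(w-w_0)^{k-i}$ has valuation at least $bi$ for $1\le i\le k$. The coefficient of $(w-w_0)^{k-1}$ in $h_0$ is $kw_0$. So $J\subset\fb^k$ implies $v(w_0)\geq b$, which means $\fb=(w,\pi^b)$. For this ideal the condition is $b\le\alpha$. This proves \eqref{eq:ideal}.

Suppose that the conditions in \eqref{eq:ideal} hold, and let $C^b$ be the blow-up of $\fb$. It is a family of nodal curves with one new tail $E$, whose node has the equation $w\cdot(\pi^b/w)=\pi^b$. Thus $v(\tau_E)=b$. The $\sigma_j$ are sections of $M\otimes\fb^k\cO_{C^b}$, which has degree $k$ on $E$. The node is not a base point, because $h_0/w^k$ takes the value $1$ there.

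In the coordinate $w'=w/\pi^b$ on $E$, the base ideal is generated by the reductions of the polynomials $\pi^{-bk}h_j(\pi^bw')$. The first is monic of degree $k$ with no $w'^{\,k-1}$ term, and the others have degree less than $k$. So they have a common zero of order $k$ exactly when all their coefficients in degree less than $k$ vanish. In other words,
\begin{equation}\label{eq:conc}
E\text{ has a point of length }k\quad\Longleftrightarrow\quad b<\alpha .
\end{equation}
Hence ($*$) holds on $E$ exactly when $b\le e$, and either $b=\alpha$ or $b=e$. Since $b\le\alpha$, this means
\begin{equation}\label{eq:b}
b=\min(\alpha,e).
\end{equation}

\smallskip
{\sc Step 3}: \emph{Existence of the limit.}

After a further base change, the number \eqref{eq:b} is an integer at each point of length $k$. Blow up all these points as in Step 2. Then ($*$) holds, and all lengths are at most $k$.

We check that the weighted curve lies in $\fM$. An old component gains a special point and loses weight $k$ for each point of it that is blown up. Since $2g-2+n>0$, every rational component had a special point. So a modified component is not a tail. If it is a bridge, then it was a tail of weight greater than $k$ and was blown up once, so its weight is still positive.

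\smallskip
{\sc Step 4}: \emph{Uniqueness of the limit.}

Let $(C',M',\sigma')$ be any extension in $\cM$. Contract the $k$-tails of its special fiber, and call the resulting family $C''$. It is smooth over $D$ at the image $p$ of a $k$-tail $E$. Put $b=v(\tau_E)$. Choose a section through a smooth point of $E$, and let $w=w_0$ be its image in $C''$. Near $E$, the minimal resolution of $C'$ is obtained from $C''$ by $b$ successive point blow-ups along this section. Contracting the chain of $b-1$ intermediate curves shows that $C'$ is the blow-up of $\fb=(w-w_0,\pi^b)$.

The bundle $M'\otimes(\fb\cO_{C'})^{-k}$ has degree zero on $E$. After twisting in this way at every $k$-tail, $M'$ descends to a line bundle $M''$ on $C''$. The $\sigma'_j$ become sections of $M''$ that lie in $\fb^kM''$ near $p$. The node of $E$ is not a base point, so $p$ has length exactly $k$. By ($*$), there are no other points of length $k$.

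The quasimap on $C''$ is $k$-stable. To see this, consider a component that receives $j\geq1$ contracted tails. Its weight is at least $jk>0$. If it becomes a tail and $j=1$, then it was a bridge of positive weight. So in every case a tail of $C''$ has weight greater than $k$.

By uniqueness of the $k$-stable limit, the identification of the generic fibers extends to an isomorphism of $(C'',M'',\sigma')$ with $(C,M,\sigma)$. By \eqref{eq:ideal}, \eqref{eq:conc} and \eqref{eq:b}, the ideals $\fb$ are those used in Step 3. So the identification also extends to an isomorphism of $(C',M',\sigma')$ with the family constructed there.
\end{proof}

\section{A wall-crossing between quasimaps and stable maps}\label{sec:wall}

\subsection{Crossing the walls}
We abbreviate $\gamma_1,\dots,\gamma_n$ to $\gamma$.

\begin{proposition}[Crossing one wall]\label{prop:wall}
For $k\geq1$ and $2g-2+n>0$,
\[
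\Omega^k_{g,n}(\gamma;t)=\sum_{r\ge0}\frac1{r!}\,p_{r*}\,\Omega^{k-1}_{g,n+r}\big(\gamma,\mu_k(t,-\psi),\dots,\mu_k(t,-\psi);t\big).
\]
\end{proposition}

\begin{proof}
Fix $\beta$ and $m$, and put $[\cM]^\vir=\phi^![\fS^\tw]$. Let $i_\lambda$ be the inclusion of the point $\lambda$ in $\bA^1$. By Theorem \ref{thm:vir} and Lemma \ref{lem:cycle},
\begin{equation}\label{eq:fibers}
\begin{aligned}
i_1^![\cM]^\vir&=[Q^k_{g,n|m}(X,\beta)]^\vir,\\
i_0^![\cM]^\vir&=\sum_{r\geq0}\frac1{r!}\,\nu_{r*}\big(a_1\cdots a_r\,[\mathcal N_r]^\vir\big).
\end{aligned}
\end{equation}
The class $\Theta=\prod_i\gamma_i(x_i)\prod_jt(y_j)$ is defined on all of $\cM$. By Proposition \ref{prop:M}, the map $(\ft,\lambda):\cM\to\ol M_{g,n}\times\bA^1$ is proper. The push-forward of $\Theta\cap[\cM]^\vir$ is a Borel--Moore class on $\ol M_{g,n}\times\bA^1$, so its Gysin restrictions to $\lambda=0$ and $\lambda=1$ agree. Hence the two classes in \eqref{eq:fibers} have the same image under $\ft_*(\Theta\cap\,\cdot\,)$.

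We now evaluate the contribution of a piece of $\mathcal N_r$, in the notation of Lemma \ref{lem:special}. The map $\ft$ factors through $Q'$, and on $Q'$ it is $p_r\circ\ft$. The insertions at $x_1,\dots,x_n$, and at the light markings outside the chosen tails, are pulled back from $Q'$. The other insertions come from the equivariant classes $t(y_j)$ on the stacks $A_{\beta_i,m_i}$.

The tangent line at $x_{n+i}$ has first Chern class $-\psi_{n+i}$. So integration along the fibers of $\mathcal A_i\to Q'\times\IY$ is equivariant push-forward followed by the substitution $z=-\psi_{n+i}$. The virtual class of the piece is the Gysin pullback along the diagonal, and this commutes with proper push-forward. Therefore the $i$-th tail, with its factor $a_i$, contributes the class
\[
\ev_{n+i}^*\Big(\mathbf a\,\check\ev_*\Big(\prod_jt(y_j)\cap[A_{\beta_i,m_i}]^\vir\Big)\Big)\Big|_{z=-\psi_{n+i}}
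\]
on $Q'$, and the product of these classes is capped with $[Q']^\vir$.

There are $m!/(m_0!\cdots m_r!)$ distributions of the light markings with given sizes, and they contribute equally. Multiply by $q^\beta/m!$ and sum over $\beta$ and $m$. By \eqref{eq:mu}, this gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\mu_{\le k}=\mu_1+\dots+\mu_k$. We show by induction on $k$ that, for all $n$ and $\gamma$,
\[
\Omega^k_{g,n}(\gamma;t)=\sum_{r\ge0}\frac1{r!}\,p_{r*}\,\Omega^Y_{g,n+r}\big(\gamma,\mu_{\le k}(t,-\psi),\dots,\mu_{\le k}(t,-\psi)\big).
\]
For $k=0$ this is the identity $\Omega^0=\Omega^Y$. For $k\geq1$, apply Proposition \ref{prop:wall}, and then apply the induction hypothesis to each term. We obtain a sum of terms with $r'$ insertions of $\mu_k$ and $r''$ insertions of $\mu_{\le k-1}$, with coefficient $1/(r'!\,r''!)$. By multilinearity and symmetry, this is the required sum.

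The terms of degree $d$ on both sides do not depend on $k$ once $k\geq d$. So the formula holds for $k=\infty$, with $\sum_k\mu_k$ in place of $\mu_{\le k}$. By Proposition \ref{prop:mu}, this series is $\mu$.
\end{proof}

\subsection{Consequences}\label{sec:cor}
In this subsection $G$ acts freely on $\Xss$. The first corollary is an analog over $\ol M_{g,n}$ of the theorem of Gaio and Salamon \cite{GS}, for targets that may contain spheres.

\begin{corollary}[Semipositive targets]
Suppose that $c_1^G(TX)\cdot\beta\geq0$ whenever $A_{\beta,0}$ is non-empty. Then $\mu(0,z)=(I_0-1)z+I_1$, where $I_0\in\Lambda$ has constant term $1$ and $I_1\in H^{\le2}(Y,\Lambda)$. Moreover
\[
I_0^{\,2g-2+n}\,\Omega^\infty_{g,n}(\gamma;0)=\sum_{r\geq0}\frac1{r!}\,p_{r*}\,\Omega^Y_{g,n+r}\big(\gamma,I_1/I_0,\dots,I_1/I_0\big).
\]
If $c_1^G(TX)\cdot\beta\geq2$ for all these $\beta$, then $\Omega^\infty_{g,n}(\gamma;0)=\Omega^Y_{g,n}(\gamma)$.
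\end{corollary}

\begin{proof}
By Riemann--Roch, $A_{\beta,0}$ has virtual dimension $\dim Y-1+c_1^G(TX)\cdot\beta$. So the coefficient of $q^\beta$ in $\mu(0,z)$ has complex degree $1-c_1^G(TX)\cdot\beta$, where $z$ has degree one. This gives the form of $\mu(0,z)$, and shows that it vanishes under the stronger hypothesis.

In Theorem \ref{thm:main}, consider the terms with $r$ insertions of $I_1$ and $j$ insertions of $(1-I_0)\psi$. Put $\chi=2g-2+n+r$. By the dilaton equation, the sum over $j$ contributes the factor
\[
\sum_{j\geq0}\frac{\chi(\chi+1)\cdots(\chi+j-1)}{j!}(1-I_0)^j=I_0^{-\chi}.\qedhere
\]
\end{proof}

The second corollary says that the whole descendant theory of the quotient in genus $g\geq2$ is computed by gauge theory, using only equivariant classes of $X$ as insertions. Let $\mathfrak m$ be the ideal of series without constant term in a power series ring over $\Lambda$, where $\Lambda$ is restricted to the terms with $\beta=0$ or $\beta(L)>0$.

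\begin{corollary}[Equivariant insertions suffice]
Suppose that $X$ is projective. For every even $\mathbf t\in H^*(Y)[\psi]\mathbin{\hat\otimes}\mathfrak m$ there is $t\in H^*_G(X)[\psi]\mathbin{\hat\otimes}\mathfrak m$ such that, for all $g\geq2$,
\[
\sum_{r\geq0}\frac1{r!}\,p_{r*}\,\Omega^Y_{g,r}(\mathbf t,\dots,\mathbf t)=\Omega^\infty_{g,0}(t).
\]
\end{corollary}

\begin{proof}
We have $\cP_{0,1}=Y\times\bA^1$, where the second factor is the position of the light marking. On the fixed locus $Y\times\{0\}$, the normal bundle has Euler class $z$ and the cotangent class at the light marking is $-z$. So the $(0,1)$ term of $\mu(t,-\psi)$ is $\kappa(t)$, where $\kappa:H_G^*(X)\to H^*(Y)$ is the restriction map.

If $\beta(L)=0$, then all bubbles are constant and the map to $Y$ is constant, so $\beta=0$. Hence every other term of $\mu$ has $\beta(L)>0$ or is at least quadratic in $t$. The map $\kappa$ is surjective \cite{Kir}. Using a linear right inverse of $\kappa$, we solve $\mu(t,-\psi)=\mathbf t$ order by order. Now apply Theorem \ref{thm:main} with $n=0$.
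\end{proof}

\subsection{Singular targets and non-compact quotients}\label{sec:noncpt}
Away from $\Xss$, smoothness of $X$ was used in the proofs of Theorems \ref{thm:cpt} and \ref{thm:main} only in Lemma \ref{lem:qs}. Both theorems remain true if $X$ is a local complete intersection whose singular locus misses $\Xss$ and contains no complete curve.

To see this, note that the vertical tangent complex $\mathbb T$ of $P(X)$ is then perfect in degrees $0$ and $1$. So we must show that the sheaf $\mathcal H=\mathcal H^1(u^*\mathbb T)=u^*\mathcal H^1(\mathbb T)$ has no first cohomology. A connected component of its support is a point, or a tree of collapsed lines on which $u$ is constant. Near such a component, $\mathcal H$ is generated by the pullbacks of local generators of $\mathcal H^1(\mathbb T)$. So there it is a quotient of a sum of copies of $\cO_T$, where $T$ is finite or is a rational tree with embedded points. Since $H^1(\cO_T)=0$, the claim follows. This covers the affine targets of \cite{Zhou}.

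Condition (2) of Assumption \ref{ass} can also be dropped. Put $Y_0=\Spec R_0^G$, and choose $f_0,\dots,f_N$ to generate $R_1^G$ over $R_0^G$. A bubbled quasimap lies over a single point of $Y_0$. Theorem \ref{thm:cck} gives properness over $Y_0$, so the proof of Proposition \ref{prop:c} shows that
\[
\fG_{g,n|m}(d)\to\fQ_{g,n}(d)\times Y_0
\]
is proper. Hence $Q^k_{g,n|m}(X,\beta)$ and $A_{\beta,m}$ are proper over $Y_0$, and $\cM$ is proper over $\bA^1\times Y_0$. In particular $\check\ev$ is proper, and $\mu$ is defined. Theorem \ref{thm:main} then holds, with the same proof, in the Borel--Moore homology of $\ol M_{g,n}\times Y_0$.

\appendix
\section{Some algebro-geometric results}

Let $W$ be an irreducible affine variety with an action of a reductive group $G'$ and a character for which $W^{\mathrm{ss}}=W^{\mathrm s}$. A \emph{prestable quasimap} is a representable map from a twisted curve to $[W/G']$ such that the preimage of the unstable locus is a finite set of smooth unmarked points. Let $M$ be the line bundle given by the character. The quasimap is \emph{$\epsilon$-stable} if $\omega_C(\sum x_i)\otimes M^\epsilon$ is ample and all lengths are at most $1/\epsilon$. It is \emph{$(0+)$-stable} if this holds for all small $\epsilon>0$.

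\begin{theorem}[{Affine targets, \cite[Theorem 7.1.6]{CKM} and \cite[Theorem 2.7, \S2.4.3]{CCK}}]\label{thm:cck}
For $\epsilon\in\Q_{>0}\cup\{0+\}$, the $\epsilon$-stable quasimaps of given genus, number of markings and degree form a Deligne--Mumford stack that is proper over $\Spec\C[W]^{G'}$. No condition on the singularities of $W$ is required.
\end{theorem}

\begin{theorem}[{Stable maps, \cite[Theorem 1.4.1]{AV} and \cite{BM}}]\label{thm:av}
Let $\mathcal Z$ be a Deligne--Mumford stack that is proper over a Noetherian $\C$-scheme $S$ and has projective coarse space. The twisted stable maps to the fibers of $\mathcal Z\to S$ of given genus, number of markings and degree form a Deligne--Mumford stack that is proper over $S$. A family of non-constant maps from nodal curves to a projective scheme has a stabilization, which commutes with base change.
\end{theorem}

\begin{theorem}[{Twisted curves, \cite{Ols2}}]\label{thm:tw}
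The stack $\fM^\tw_{g,n}$ is smooth and algebraic. In suitable versal coordinates, the map that takes a twisted curve to its coarse curve raises the smoothing parameter of a node of order $a$ to the $a$-th power, and is the identity on the other coordinates.
\end{theorem}

\begin{theorem}[{Virtual pullback, \cite{Man,STV,Khan}}]\label{thm:vir}
Let $\phi:\mathcal X\to\mathfrak Y$ be a quasi-smooth morphism from a derived Deligne--Mumford stack of finite type to an algebraic stack of finite type with affine stabilizers. For every morphism $\mathfrak Y'\to\mathfrak Y$ of such stacks there is a map
\[
\phi^!:A_*(\mathfrak Y')\to A_*(\mathcal X\times_{\mathfrak Y}\mathfrak Y').
\]
These maps have the following properties.
\begin{enumerate}
\item They commute with push-forward by finite representable morphisms, and with Gysin maps of regular embeddings.
\item If $\mathfrak Y'$ is smooth, then $\phi^![\mathfrak Y']$ is the virtual class of the derived fiber product.
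\end{enumerate}
Moreover, if quasi-smooth Deligne--Mumford stacks $\mathcal X_1$, $\mathcal X_2$ map to a smooth Deligne--Mumford stack, the virtual class of their derived fiber product is the Gysin pullback of $[\mathcal X_1]^\vir\times[\mathcal X_2]^\vir$ along the diagonal. The same holds equivariantly and for associated fiber bundles.
\end{theorem}

\begin{theorem}[{Virtual localization, \cite{GP,AKLPR}}]\label{thm:loc}
Let $\C^*$ act on a proper quasi-smooth Deligne--Mumford stack $\mathcal X$. Let $i:F\to\mathcal X$ be the fixed locus, taken after passing to a finite cover of $\C^*$ if necessary. After inverting $z$,
\[
[\mathcal X]^\vir=i_*\big([F]^\vir/e(N^\vir)\big).
\]
\end{theorem}

\end{document}
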